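\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Universality of adjacency]{Deformations of plane curve singularities and universality of adjacency}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14B07, 14H20, 32S30; Secondary 68Q17}

\begin{abstract}
We show that Arnold's adjacency problem for plane curve singularities contains every system of polynomial equations. Given an affine scheme $Z$ of finite type over $\bZ$, we construct equisingularity types $T$ and $T'$ such that every germ of type $T$ deforms to $T'$ if $Z$ has a point over the ground field, and no germ does otherwise. Over $\bC$, deciding adjacency is polynomial-time equivalent to deciding whether a point lies in the closure of the image of a polynomial map. A similar universality holds for the question of whether some germ equisingular to $u^a+v^b$ deforms to a given type. We also show that adjacency depends on the characteristic, and that it is not detected by Dynkin diagrams, Milnor lattices or the spectrum.
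\end{abstract}

\maketitle

\section{Introduction}
The first question about the deformations of a singularity is which other singularities they contain. This is the {\it adjacency problem}, raised by Arnold together with his classification of critical points (see \cite{agv}). At the beginning of the classification the answer is combinatorial. For the simple singularities it is read off the Dynkin diagram (see \cite{lyashko}). For the unimodal singularities it is expressed in terms of Milnor lattices, by work of Brieskorn \cite{brieskorn}, Pinkham \cite{pinkham}, Looijenga \cite{looijenga} and others. Laza \cite{laza} carried this program to the trimodal singularity $N_{16}$, the ordinary $5$-fold point. Using its $\bC^*$-action and the periods of $K3$ surfaces, he characterized the combinations of simple singularities on a nearby fiber by lattice embeddings. The aim behind these results is to understand the deformations of singularities of higher modality.

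\smallskip

In general one has mostly necessary conditions, such as the inclusion of Dynkin diagrams and the semicontinuity of the spectrum \cite{steenbrink}. Pham \cite{pham} found that the answer can change within an equisingularity class. Accordingly, there are two versions of the problem: one can ask whether {\it every} germ of type $T$ deforms to the type $T'$ (Arnold's definition), or whether {\it some} germ does. For plane curves, a type is a simple combinatorial object and there are encouraging partial results. Alberich-Carrami\~nana and Ro\'e \cite{ar} described the adjacencies realized by pencils in terms of Enriques diagrams, and gave a necessary condition and a sufficient condition in general. Fern\'andez de Bobadilla, Pe Pereira and Popescu-Pampu \cite{fpp} produced many adjacencies from inequalities between valuations. Kerner \cite{kerner} obtained combinatorial obstructions for $\delta$-constant deformations. A general criterion has remained out of reach.

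\smallskip

The purpose of this paper is to determine how hard the problem is. We prove that {\it for every polynomial map $\Phi$ with integer coefficients there are explicit types $T$ and $T'$ such that all germs of type $T$ deform to $T'$ if $0$ lies in the closure of the image of $\Phi$, and none of them does otherwise.} The types do not depend on the ground field, and their Milnor numbers are polynomial in the size of $\Phi$. Conversely, every instance of either version of the adjacency problem over $\bC$ is a closure problem of this kind and of comparable size. Thus a criterion for the adjacency of plane curve singularities would be a criterion for an arbitrary degeneration problem, and in particular for the solvability of arbitrary equations. We now describe the content of the paper. Precise statements are given at the start of each section.

\smallskip

In section \ref{sectpatterns} we consider deformations that preserve the multiplicity and the $\delta$-invariant, and in which a single tangent line splits into several. After one blow-up, the curves that we use are unions of graphs $y=p_i(x)$ over the exceptional line. The deformation problem then becomes the problem of prescribing the zeros of the differences $p_i-p_j$ (theorem \ref{thmpattern}). The tangent directions of the nearby singularity will be our unknowns.

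\smallskip

In section \ref{sectrelations} we show that a suitable group of three branches imposes one relation on these directions (theorem \ref{thmrelations}). The most important relation says that two directions are interchanged, up to a small error, by the inversion of the line with a given center and a given fixed point. Addition and multiplication can be expressed by inversions. Because of the error, the relation can be realized for every value of the moduli of the singularity, and this is what allows us to treat Arnold's version of the problem. On the other hand, errors can accumulate. In section \ref{sectuniversal} we use further branches to impose inequalities that keep them under control, and we obtain the main result (theorem \ref{mainthm}).

\smallskip

One could hope that the difficulty disappears for singularities with $\bC^*$-action, to which the methods of Pinkham and Laza apply. In section \ref{sectcstar} we show that this is not so. The solvability of any system of equations with integer coefficients is equivalent to the existence of a quasi-homogeneous germ of the type of $u^a+v^b$ that deforms to a given type (theorem \ref{thmcstar}).

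\smallskip

The last section contains the applications. Both versions of the adjacency problem are polynomial-time equivalent to the closure problem, which Guo, Saxena and Sinhababu \cite{gss} studied under the name of approximate polynomial satisfiability (theorem \ref{thmcomplexity}). An adjacency can hold in exactly the characteristics belonging to a prescribed finite set of primes. The exceptional locus in Pham's phenomenon can be any subvariety defined over $\bZ$. Finally, we give explicit types $T$ and $T'$ such that the Dynkin diagram of $T'$ is contained in one of $T$ and the spectral inequalities hold, but no germ of type $T$ deforms to $T'$ (theorem \ref{thmdynkin}).

\smallskip

Encoding equations by configurations goes back to von Staudt, and our results belong to the family of universality theorems of Mn\"ev \cite{mnev} and Vakil \cite{vakil}. Deformations of germs branch by branch were studied by de Jong and van Straten \cite{djvs} and by Kerner \cite{kerner}. Plamenevskaya and Starkston \cite{ps} used incidence theorems to exhibit topological arrangements that no such deformation realizes. In our situation no incidences between labeled branches can be prescribed, since the input is only a pair of types, and the moduli of the germ are not at our disposal. We note that all our germs are reducible and of high multiplicity. We make no claim about adjacencies between irreducible germs, or about the simple singularities on a nearby fiber.

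\subsection*{Notations and Conventions}
The ground field $k$ is algebraically closed, of any characteristic. A {\it germ} is a reduced non-unit $f\in k[[u,v]]$. Its {\it type} is its equisingularity class, given by the multiplicity sequences of the branches and their mutual intersection numbers (see \cite{wall,campillo}). Thus it makes sense to consider the same type over different fields. Over $\bC$, the type is equivalent to the embedded topological type.

We let $K$ be an algebraic closure of $k((t))$, with its absolute value $|\cdot|$, and put $\fm=\{a\in K: |a|<1\}$. The absolute value of a vector is the maximum over its coordinates. The letter $R$ denotes the ring of integers of a finite extension of $k((t))$ in $K$, which we enlarge whenever necessary. A {\it lift} of a power series over $k$ is a power series over $R$ that reduces to it. By Weierstrass preparation, a lift of a series of order $N$ in $k[[x]]$ is a unit times a monic polynomial of degree $N$ with roots in $\fm$. A unit $U\in R[[x]]$ satisfies $|U(a)|=1$ for all $a\in \fm$.

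A germ $f$ {\it deforms to} the type $T'$ if it has a lift $F\in R[[u,v]]$ that has type $T'$ as an element of $K[[u,v]]$. Over $\bC$ this agrees with the usual analytic notion (see \S\ref{sectjets}). The type $T$ is {\it adjacent} to $T'$ if every germ of type $T$ deforms to $T'$. It is {\it weakly adjacent} to $T'$, written $T\to T'$, if some germ of type $T$ does.

For a polynomial map $\Phi:k^n\to k^l$ and $b\in k^l$, we use the standard description of the Zariski closure by curves (see \cite[\S4.1]{gss}):
\begin{equation}\label{closure}
b\in\overline{\Phi(k^n)}\iff |\Phi(z)-b|<1 \textrm{ for some } z\in K^n.
\end{equation}
Polynomials with integer coefficients are given by {\it circuits}. A circuit is a sequence of {\it nodes}, each of which is the constant $1$, an input variable, or the sum, difference or product of two earlier nodes, together with a list of output nodes. Its {\it size} is the number of nodes plus the number of outputs. The integers describing a type are written in unary, so that the size of a type is polynomially related to its Milnor number.

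\section{Deformations that split the tangent cone}\label{sectpatterns}
In this section we introduce a class of pairs of types $(T,T')$ for which the deformations from $T$ to $T'$ can be described by power series in one variable.

\begin{definition}
A {\it contact matrix} on $I=\{0,1,\dots,r\}$ is a symmetric collection $\nu=(\nu(i,j))_{i\neq j}$ of integers $\geq 2$ such that, for any three indices, the minimum of the three entries is attained at least twice. Equivalently, there are series $\varphi_0=0,\varphi_1,\dots,\varphi_r\in k[[x]]$ with $\ord(\varphi_i-\varphi_j)=\nu(i,j)\geq 2$.
\end{definition}

A finite family $(\nu^P)_{P\in\calP}$ of contact matrices defines a type $\bT((\nu^P)_{P\in \calP})$ as follows. Blow up the origin, and let $E$ be the exceptional line. We require that the strict transform meet $E$ in a set of points indexed by $\calP$, and that at the point $P$ it have $r$ smooth branches which, together with $E$ as branch number $0$, have intersection matrix $\nu^P$. The branch $(P,i)$ of the germ has multiplicity sequence $(\nu^P(0,i),1,1,\dots)$, and the intersection numbers are given by Noether's formula. Conversely, the type determines the family up to renumbering the points, and the branches at each point.

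\begin{definition}
A {\it pattern} is a family $(\nu^P)_{P\in \calP}$ of contact matrices on $I$ whose sum $\nu=\sum_P\nu^P$ is again a contact matrix. The {\it types of the pattern} are $T=\bT(\nu)$ and $T'=\bT((\nu^P)_{P\in\calP})$.
\end{definition}

The two types have the same multiplicity $m=\sum_{i>0}\nu(0,i)$ and the same $\delta$-invariant $\binom{m}{2}+\sum_{0<i<j}\nu(i,j)$. A germ $f$ of type $T$ has a single tangent line, which we always take to be $u=0$. In the chart $x=u/v$, $y=v$ of the blow-up, its strict transform is a union of graphs $y=\varphi_i(x)$. We call the $\varphi_i$ the {\it sections} of $f$. We put $\varphi_0=0$, and number the sections so that $\ord(\varphi_i-\varphi_j)=\nu(i,j)$.

\begin{theorem}\label{thmpattern}
Let $T$ and $T'$ be the types of a pattern. A germ $f$ of type $T$ deforms to $T'$ if and only if there are lifts $p_i$ of its sections (with $p_0=0$), distinct points $x_P\in\fm$, and permutations $\sigma_P$ of $I$ fixing $0$, such that for all $i\neq j$
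\begin{equation}\label{eqpattern}
p_i-p_j=(\textrm{unit})\cdot\prod_{P\in\calP}(x-x_P)^{\nu^P(\sigma_P(i),\sigma_P(j))}.
\end{equation}
\end{theorem}

Over $\bC$, the necessity of this condition is a form of Teissier's theorem on simultaneous normalization \cite{teissier} (compare \cite{kerner}). We give a proof that works in all characteristics.

\subsection{Deforming the sections}
\begin{lemma}\label{lemmalift}
Let $p_1,\dots,p_r$ be arbitrary lifts of the sections of $f$. Then $f$ has a lift $F$ whose strict transform over $K$ meets $E$ exactly at the zeros in $\fm$ of $p_1\cdots p_r$, and is the union of the graphs $y=p_i(x)$ near each of these points.
\end{lemma}
\begin{proof}
Write $y-p_i(x)=(\textrm{unit})\cdot\chi_i(x,y)$, where $\chi_i\in R[[y]][x]$ is a Weierstrass polynomial in $x$ of degree $m_i=\ord\varphi_i$. Then $F_i=v^{m_i}\chi_i(u/v,v)$ belongs to $R[[u,v]]$. Its leading form has degree $m_i$ and is monic in $u$. Hence, on both fibers, its strict transform lies in our chart and is given by $\chi_i=0$. In particular, $F_i$ reduces to an equation of the $i$-th branch of $f$. We take $F$ to be $F_1\cdots F_r$ times a suitable unit of $k[[u,v]]$.
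\end{proof}

\subsection{Proof of Theorem \ref{thmpattern}}
The sufficiency follows from lemma \ref{lemmalift}. Conversely, let $F$ be a lift of $f$ of type $T'$. Then $F$ has multiplicity $m$, and its leading form $F_m$ reduces to a non-zero multiple of $u^m$. Thus the points where its strict transform meets $E$, namely the roots $x_P$ of $F_m(x,1)$, lie in $\fm$. By Weierstrass preparation,
$$y^{-m}F(xy,y)=(\textrm{unit})\cdot G(x,y),$$
where $G\in R[[x]][y]$ is monic of degree $r$ and reduces to $\prod_{i>0}(y-\varphi_i)$.

At $x_P$ the strict transform has $r$ smooth branches tangent to $E$. Therefore $G=\prod_{i>0}(y-\psi_{P,i})$ with $\psi_{P,i}\in K[[x-x_P]]$, and these series have contact matrix $\nu^P$. A simple root of $G$ is obtained from a finite truncation by Newton's method. Enlarging $R$, we may thus assume that $x_P$ and all coefficients of the $\psi_{P,i}$ lie in the fraction field of $R$.

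The discriminant $\Delta\in R[[x]]$ of $G$ is a lift of a series of order $2\sum_{0<i<j}\nu(i,j)$, and it vanishes at $x_P$ to order $2\sum_{0<i<j}\nu^P(i,j)$. Hence the $x-x_P$ are its only prime factors. It follows that the normalization of $R[[x]][y]/(G)$ is \'etale over $R[[x]]$ at every prime of height one: at $(x-x_P)$ because $G$ splits over the completion, and at the other primes because $\Delta$ is invertible there. By the purity of the branch locus it is \'etale over $R[[x]]$. This ring is complete with algebraically closed residue field, so the normalization is a product of $r$ copies of it.

We conclude that $G=\prod_{i>0}(y-p_i)$ for lifts $p_i$ of the $\varphi_i$. Define $\sigma_P$ by $p_i=\psi_{P,\sigma_P(i)}$. For $i,j>0$ the series $p_i-p_j$ divides $\Delta$, and $p_i$ divides $G(x,0)$, which is a unit times $F_m(x,1)$. So all their zeros are among the $x_P$, and (\ref{eqpattern}) follows. \qed

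\section{Relations between tangent directions}\label{sectrelations}
We now use patterns to impose conditions on the points $x_P$. Let $\calP$ be a finite set. A {\it configuration} is a family $(x_P)\in\fm^{\calP}$ of points, not necessarily distinct. For an effective divisor $\alpha=\sum\alpha(P)P$ on $\calP$, we write $|\alpha|$ for its degree, and we put
$$[\alpha]=\prod_{P}(x-x_P)^{\alpha(P)}.$$

\begin{definition}
A {\it relation} is a triple $(\alpha,\beta,\gamma)$ of non-zero effective divisors with disjoint supports, such that the minimum of the three degrees is attained at least twice. An {\it initial value} for it is a triple of units $U_0,V_0,W_0\in k[[x]]$ with $U_0x^{|\alpha|}-V_0x^{|\beta|}=W_0x^{|\gamma|}$. A configuration {\it satisfies} the relation with this initial value if there are lifts $U,V,W$ of these units such that
\begin{equation}\label{eqrelation}
U[\alpha]-V[\beta]=W[\gamma].
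\end{equation}
It satisfies the relation {\it properly} if, in addition, $[\alpha]$ and $[\beta]$ have no common root.
\end{definition}

These notions are invariant under translation of the configuration by an element of $\fm$. The main result of this section says that any list of relations can be expressed by a pair of types.

\begin{theorem}\label{thmrelations}
To a list of relations $(\alpha_g,\beta_g,\gamma_g)$, $g=1,\dots,\ell$, one can associate a pattern whose types $T$ and $T'$ have the following properties.
\begin{itemize}
\item[i)] The sections of a germ $f$ of type $T$ determine an initial value for each relation, and all collections of initial values occur. If $|\alpha_g|=|\beta_g|$, then the ratio $U_0(0)/V_0(0)$ for the $g$-th relation is an analytic invariant of the curve $f=0$.
\item[ii)] The germ $f$ deforms to $T'$ if and only if some configuration of distinct points satisfies all the relations with these initial values.
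\end{itemize}
The pattern is independent of $k$. It can be computed in time polynomial in $\ell$, in $|\calP|$, and in the degrees of the divisors.
\end{theorem}

After the proof, we describe the relations that we need (\S\ref{sectbasic}), and the way they encode arithmetic (\S\ref{sectarithmetic}).

\subsection{Proof of Theorem \ref{thmrelations}}\label{proofrelations}
The point is to choose the pattern so that the permutations in theorem \ref{thmpattern} are forced. Let $s=|\calP|$, and let $D$ be an integer larger than the degrees of all the divisors. The non-zero indices are $g1,g2,g3$ for $g=1,\dots,\ell$, and we say that these three have {\it level} $g$. Define
\begin{align*}
\nu^P(0,g1)&=gD+\alpha_g(P),\\
\nu^P(0,g2)=\nu^P(0,g3)&=gD+\beta_g(P),\\
\nu^P(g1,g2)=\nu^P(g1,g3)&=gD+\gamma_g(P),\\
\nu^P(g2,g3)&=(g+1)D,
\end{align*}
and $\nu^P(i,j)=\nu^P(0,i)$ if $j$ has higher level than $i$. At least two of $\alpha_g(P)$, $\beta_g(P)$, $\gamma_g(P)$ vanish, and all three are less than $D$. Hence $\nu^P$ is a contact matrix. The sum $\nu$ is given by the same formulas, with $sD$ in place of $D$ and the degrees of the divisors in place of their values at $P$. It is a contact matrix by the definition of a relation.

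For a germ $f$ of type $T$, the $g$-th initial value is defined by
$$\varphi_{g1}=U_0x^{sgD+|\alpha_g|},\quad \varphi_{g2}=V_0x^{sgD+|\beta_g|},\quad \varphi_{g1}-\varphi_{g2}=W_0x^{sgD+|\gamma_g|}.$$
Also, $\varphi_{g3}-\varphi_{g2}=S_gx^{s(g+1)D}$ for a unit $S_g$. Conversely, these formulas define the sections of a germ of type $T$ for arbitrary initial values. The level of a branch is determined by its multiplicity. Within a level, $g2$ and $g3$ are the two sections with the highest contact, and they have the same leading coefficient. A change of the coordinates $u,v$ lifts to the blow-up and preserves $E$, so it multiplies the leading coefficients of all sections of a given order by the same constant. This proves i).

Suppose that a configuration of distinct points satisfies the relations, with units $U_g,V_g,W_g$. Put $\Pi=\prod_P(x-x_P)$ and
\begin{equation}\label{eqsections}
p_{g1}=\Pi^{gD}U_g[\alpha_g],\quad p_{g2}=\Pi^{gD}V_g[\beta_g],\quad p_{g3}=p_{g2}+S_g\Pi^{(g+1)D}.
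\end{equation}
These are lifts of the sections of $f$. The quotient of $\Pi^D$ by any of $[\alpha_g]$, $[\beta_g]$, $[\gamma_g]$ lies in the maximal ideal of $R[[x]]$. Therefore, adding a multiple of $\Pi^{(g+1)D}$ to $p_{g1}$, $p_{g2}$ or $p_{g1}-p_{g2}$ only multiplies it by a unit. It follows that (\ref{eqpattern}) holds with all $\sigma_P$ trivial, and $f$ deforms to $T'$.

Conversely, assume (\ref{eqpattern}). Comparing the orders of the reductions, we get
\begin{equation}\label{eqsum}
\sum_P\nu^P(\sigma_P(i),\sigma_P(j))=\nu(i,j).
\end{equation}
We claim that all $\sigma_P$ preserve the levels. Suppose that they preserve the levels below $g$, and let $i$ have level $g$. Every term of the sum (\ref{eqsum}) for the pair $(0,i)$ is at least $gD$. If some $\sigma_P(i)$ had level above $g$, the sum would be at least $sgD+D>\nu(0,i)$. The claim follows by induction.

Next, every term of the sum for the pair $(g2,g3)$ is at most $(g+1)D$, with equality only if $\sigma_P$ preserves this pair. Since the sum is $s(g+1)D$, every $\sigma_P$ preserves the pair and fixes $g1$. Thus $p_{g1}$, $p_{g2}$ and $p_{g1}-p_{g2}$ are units times $\Pi^{gD}[\alpha_g]$, $\Pi^{gD}[\beta_g]$ and $\Pi^{gD}[\gamma_g]$ respectively. Dividing by $\Pi^{gD}$ gives (\ref{eqrelation}), with the initial value determined by $f$. \qed

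\subsection{The basic relations}\label{sectbasic}
The next lemma allows us to construct configurations without worrying about coincidences among the points.

\begin{lemma}\label{lemmaopen}
If a configuration satisfies a relation properly, then so does every sufficiently close configuration, with the same initial value.
\end{lemma}
\begin{proof}
Use primes for the nearby configuration. The resultant of $[\alpha]'$ and $[\beta]'$ can be written as $c=a[\alpha]'+b[\beta]'$ with $a,b\in R[x]$. Near the given configuration, $|c|$ is constant and non-zero. If the configurations are close enough, then $U[\alpha]'-V[\beta]'-W[\gamma]'=cS$, where $S\in R[[x]]$ reduces to $0$. We replace $U$ by $U-aS$ and $V$ by $V+bS$.
\end{proof}

We use three kinds of relations. The points denoted by $\pi$ are {\it auxiliary}: new ones are added to $\calP$ each time a relation is introduced. Their role is to absorb the zeros that we do not want to prescribe.

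\begin{lemma}[Inversions]\label{lemmainversion}
Let $0<\eta<1$, and consider the relation
$$(A+B,\ 2M,\ C+\pi+\pi').$$
\begin{itemize}
\item[i)] If it is satisfied and its six points have absolute value at most $\eta$, then
$$(x_C-x_A)(x_C-x_B)=(1+\epsilon)(x_C-x_M)^2\quad\textrm{with } |\epsilon|\leq\eta.$$
\item[ii)] Suppose that $x_A,x_B,x_C,x_M$ have absolute value at most $\eta^3$, that they satisfy this equation with $\epsilon=0$, and that $x_M\neq x_A,x_B$. Then, for every initial value, the relation is properly satisfied for suitable $x_\pi,x_{\pi'}$ of absolute value at most $\eta$.
\end{itemize}
\end{lemma}
\begin{proof}
Modulo the ideal of elements of absolute value at most $\eta$, equation (\ref{eqrelation}) reads $(U-V)x^2\equiv Wx^3$. Hence $U-V\equiv Wx$, and $|U(x_C)-V(x_C)|\leq\eta$. Evaluating (\ref{eqrelation}) at $x_C$ gives i), with $1+\epsilon=V(x_C)/U(x_C)$.

For ii), note that $U_0(0)=V_0(0)$. Take $V=V_0$ and $U=U_0\cdot V_0(x_C)/U_0(x_C)$. Then $U[\alpha]-V[\beta]$ vanishes at $x_C$, and it is congruent to $W_0x^3$ modulo elements of absolute value at most $\eta^3$. So it has three zeros in $\fm$, all of absolute value at most $\eta$. We let $x_\pi$ and $x_{\pi'}$ be the remaining two.
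\end{proof}

In the other two relations there is a distinguished point $o\in\calP$, and we assume that $x_o=0$.

\begin{lemma}[Inequalities]\label{lemmainequality}
Let $\alpha$ and $\beta$ be non-zero effective divisors with disjoint supports not containing $o$, and let $b=|\beta|$. Consider the relation
$$(\alpha+(b+1)\pi,\ \beta,\ o+\pi_1+\dots+\pi_{b-1}).$$
If it is satisfied by distinct points, then $|[\beta](0)|<|[\alpha](0)|$. Conversely, suppose that the non-auxiliary points are distinct and that this inequality holds. Then, for every initial value, the relation is properly satisfied for a suitable choice of the auxiliary points.
\end{lemma}
\begin{proof}
Evaluating (\ref{eqrelation}) at $0$ gives
\begin{equation}\label{eqpi}
U(0)\,[\alpha](0)\,(-x_\pi)^{b+1}=V(0)\,[\beta](0),
\end{equation}
which implies the inequality. Conversely, take $V=V_0$ and $U=(1+\tau)U_0$ with $\tau\in\fm$, and solve (\ref{eqpi}) for $x_\pi$. By the inequality, $x_\pi\in\fm$. For all but finitely many $\tau$, it is not a root of $[\beta]$. The left side of (\ref{eqrelation}) is now a lift of $W_0x^b$ vanishing at $0$, and we let the $x_{\pi_i}$ be its remaining zeros.
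\end{proof}

\begin{lemma}[Moduli]\label{lemmamodulus}
Consider the relation $(e,P,o)$ with a given initial value, and put $\lambda=U_0(0)/V_0(0)\in k\setminus\{0,1\}$. A configuration with $x_e\neq0$ satisfies the relation if and only if $|x_P/x_e-\lambda|<1$, and then it does so properly.
\end{lemma}
\begin{proof}
Evaluating (\ref{eqrelation}) at $0$ gives $x_P/x_e=U(0)/V(0)$. Conversely, take $V=V_0$ and $U=U_0\cdot x_P/(\lambda x_e)$. The left side of (\ref{eqrelation}) is then a lift of $W_0x$ vanishing at $0$. Finally, $x_P\neq x_e$ since $\lambda\neq1$.
\end{proof}

\subsection{Arithmetic by inversions}\label{sectarithmetic}
By an {\it inversion equation} we mean an equation
\begin{equation}\label{eqinversion}
(z_C-z_A)(z_C-z_B)=(z_C-z_M)^2.
\end{equation}
A solution is {\it non-degenerate} if $z_M\neq z_A,z_B$. We allow the constants $0$ and $1$ among the four entries. The first part of the next lemma is a form of Hua's identity.

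\begin{lemma}\label{lemmahua}
Let $a,b,c$ be non-zero elements of an algebraically closed field.
\begin{itemize}
\item[i)] We have $a=b+c$ if and only if there are $b',c'$ such that
$$bb'=a^2,\qquad cc'=a^2,\qquad (a-b')(a-c')=a^2.$$
\item[ii)] We have $a=bc$ if and only if there is $a'$ such that $bc=a'^2$ and $a\cdot1=a'^2$.
\end{itemize}
These five equations are inversion equations. The solutions are non-degenerate in case i), and also in case ii) if $b\neq c$ and $a\neq1$.
\end{lemma}
\begin{proof}
If $b'=a^2/b$ and $c'=a^2/c$, the third equation of i) becomes $(b-a)(c-a)=bc$, that is $a=b+c$. Item ii) is clear. The third equation of i) has $z_C=a$ and $z_M=0$, and the other four have $z_C=0$. The non-degeneracy follows from $a\neq b,c$ and $b',c'\neq0$ in case i), and from $a'\neq b,c,a,1$ in case ii).
\end{proof}

To apply the lemma to a circuit, we must avoid nodes that take the value $0$. As in the proofs of Mn\"ev's theorem (e.g. \cite{leevakil}), this is done with generic auxiliary parameters.

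\begin{lemma}\label{lemmashift}
Let $F_1,\dots,F_l\in\bZ[z_1,\dots,z_n]$ be computed by a circuit of size $L$, and let $\xi=(\xi_1,\xi_2,\xi_3)$ be new variables. There is a circuit of size $O(L)$, with inputs $\xi_1,\xi_2,\xi_3$ and $z_i+\xi_1$, that computes the $F_j+\xi_1$ and has the following property. For any value of $z$ in any field, every node other than the constant $1$ is a non-constant polynomial in $\xi$, and the two factors of every product are different polynomials in $\xi$.
\end{lemma}
\begin{proof}
For each node $a$ of the given circuit we compute $a+\xi_1$, $a+\xi_2$ and $a+\xi_3$. One of them gives the others, by $a+\xi_j=((a+\xi_i)+\xi_j)-\xi_i$. We start from $1+\xi_1$ and the inputs, and use
\begin{align*}
a\pm b+\xi_1&=((a+\xi_1)\pm(b+\xi_2))\mp\xi_2,\\
ab+\xi_3&=\xi_3+(a+\xi_1)(b+\xi_2)-\xi_1(b+\xi_2)-(a+\xi_1)\xi_2+\xi_1\xi_2,
\end{align*}
the last sum being taken from left to right. Every node obtained contains one of the monomials $\xi_i$ or $\xi_1\xi_2$ with coefficient $1$. In each product, the first factor involves $\xi_1$ and the second does not.
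\end{proof}

We call this the {\it shifted circuit}. Each of its operations is an identity $a=b+c$ or $a=bc$ between three nodes, which we replace by the equations of lemma \ref{lemmahua}. The result is the {\it inversion system} of the circuit. Its unknowns $z_P$ are indexed by a set $\calQ$ consisting of the nodes, the primed quantities of lemma \ref{lemmahua}, and a point $o$ with $z_o=0$. We denote the constant node by $e$, so that $z_e=1$. By the two lemmas, any value of $z$ together with a general value of $\xi$ gives a non-degenerate solution with $z_P\neq0$ for all $P\neq o$.

\section{The universality theorem}\label{sectuniversal}
We can now state our main result. It allows parameters, which appear as moduli of the singularity.

\begin{theorem}\label{mainthm}
Let $\Phi=(\Phi',\Phi''):\bA^n\to\bA^d\times\bA^l$ be a polynomial map with integer coefficients, given by a circuit of size $L$. One can compute, in time polynomial in $L$, two types $T$ and $T'$ with the same multiplicity and the same $\delta$-invariant, and with the following property. For every algebraically closed field $k$ there is a surjective analytic invariant
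$$\kappa:\{\textrm{germs of type }T\textrm{ over }k\}\to k^d$$
such that a germ $f$ of type $T$ deforms to $T'$ if and only if $(\kappa(f),0)\in\overline{\Phi(k^n)}$.
\end{theorem}

In particular, for $d=0$ the type $T$ is adjacent to $T'$ if $0\in\overline{\Phi(k^n)}$, and it is not even weakly adjacent to $T'$ otherwise.

\subsection{The list of relations}
Introduce variables $\zeta_1,\dots,\zeta_{2d}$, and let the $F_j$ be the polynomials $\Phi'_i(z)-\zeta_i+\zeta_{d+i}$ together with the components of $\Phi''(z)$. Form the shifted circuit of the $F_j$, and let $N$ be its number of nodes. We call the nodes $\xi_1$ and $F_j+\xi_1$ {\it small}, and the inputs $\zeta_i+\xi_1$ {\it marked}. Let $\lambda\in k^{2d}$ and $\kappa_i=\lambda_i-\lambda_{d+i}$. By (\ref{closure}), the condition $(\kappa,0)\in\overline{\Phi(k^n)}$ is equivalent to the following one.
\begin{itemize}
\item[$(*)$] {\it The inputs can be given values in $K$ for which the small nodes lie in $\fm$, and the $i$-th marked node lies in $\lambda_i+\fm$ for all $i$.}
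\end{itemize}

Put $H=N+3$. We start from the set $\calQ$ of the inversion system, add one more point $\rho$, and impose the following relations.
\begin{itemize}
\item[(R1)] The relation of lemma \ref{lemmainversion}, for each equation of the inversion system.
\item[(R2)] The relation $(e,P,o)$ of lemma \ref{lemmamodulus}, for each marked node $P$.
\item[(R3)] $|x_P|<|x_\rho|$, for each $P\neq o$ that lies in $\calQ$ or is auxiliary for (R1).
\item[(R4)] $|x_P^Hx_\rho|<|x_e^H|$ and $|x_e^Hx_\rho|<|x_P^H|$, for each node $P\neq e$.
\item[(R5)] $|x_P|<|x_e|$, for each small node $P$.
\end{itemize}
In (R3)--(R5), each inequality stands for the corresponding relation of lemma \ref{lemmainequality}. Informally, $x_\rho$ is the precision of the computation: (R3) bounds the error of each operation by it, and (R4) keeps the nodes in a range where the errors cannot grow too much.

Let $T$ and $T'$ be the types that theorem \ref{thmrelations} associates to this list. They have polynomial size. For a germ $f$ of type $T$, the relations (R2) define invariants $\lambda_1,\dots,\lambda_{2d}$, which can take arbitrary values in $k\setminus\{0,1\}$. Hence the invariant $\kappa(f)=(\lambda_i-\lambda_{d+i})_{i}$ is surjective. It remains to prove that $(*)$ holds if and only if some configuration of distinct points satisfies (R1)--(R5) with the initial values of $f$.

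\subsection{Proof of Theorem \ref{mainthm}}
\subsubsection{From a configuration to a solution}
Consider such a configuration, translated so that $x_o=0$. Put $z_P=x_P/x_e$, $\eta=|x_\rho|$ and $\Lambda=\eta^{-1/H}>1$. By (R4), every node satisfies
$$\Lambda^{-1}<|z_P|<\Lambda.$$
By (R3) and lemma \ref{lemmainversion}, the $z_P$ satisfy each equation of the inversion system up to a factor $1+\epsilon$ with $|\epsilon|\leq\eta$.

For a sum, in the notation of lemma \ref{lemmahua}, this means that
$$bb'=(1+\epsilon_1)a^2,\qquad cc'=(1+\epsilon_2)a^2,\qquad (a-b')(a-c')=(1+\epsilon_3)a^2.$$
The last equation is $b'c'-a(b'+c')=\epsilon_3a^2$. Multiplying it by $a/(b'c')$, we obtain
$$a-\frac{b}{1+\epsilon_1}-\frac{c}{1+\epsilon_2}=\frac{\epsilon_3\,bc}{(1+\epsilon_1)(1+\epsilon_2)\,a}.$$
Therefore $|a-b-c|\leq\eta\Lambda^3$. For a product, eliminating $a'$ gives $|a-bc|\leq\eta|a|\leq\eta\Lambda$.

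Now give the inputs the values $z_P$, and let $\hat z_P$ be the resulting exact value of the node $P$. We claim that the $j$-th node satisfies
\begin{equation}\label{eqerror}
|z_P-\hat z_P|\leq\eta\Lambda^{j+2}.
\end{equation}
The right side is less than $1$, since $j+2<H$. So (\ref{eqerror}) implies $|\hat z_P|\leq\Lambda$. The claim follows by induction and the ultrametric inequality: an operation multiplies the errors of its two operands by at most $\Lambda$, and introduces a new error of at most $\eta\Lambda^3$.

By (R5) and (\ref{eqerror}), the exact values of the small nodes lie in $\fm$. By (R2), the $i$-th marked node lies in $\lambda_i+\fm$. This is $(*)$.

\subsubsection{From a solution to a configuration}
Assume $(*)$. It is an open condition on the inputs, so we may take $\xi$ to be general. We get a non-degenerate solution $(z_P)_{P\in\calQ}$ of the inversion system, with $z_P\neq0$ for $P\neq o$. Choose a non-zero $x_\rho\in\fm$ such that $|x_\rho|<|z_P|^{\pm H}$ for all nodes $P$. Then choose $0<\eta<|x_\rho|$, and $c\in K^*$ such that $|cz_P|\leq\eta^3$ for all $P\in\calQ$. Put $x_P=cz_P$.

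By lemmas \ref{lemmainversion} and \ref{lemmamodulus}, the relations (R1) and (R2) are properly satisfied, with auxiliary points of absolute value at most $\eta$. All the inequalities listed in (R3)--(R5) hold, and they are open conditions. By lemma \ref{lemmaopen}, we can make the points chosen so far distinct while keeping these properties and keeping $x_o=0$. Lemma \ref{lemmainequality} now provides auxiliary points for which the relations (R3)--(R5) are properly satisfied. A second application of lemma \ref{lemmaopen} makes all the points distinct. \qed

\section{Singularities with $\bC^*$-action}\label{sectcstar}
The type $T$ of theorem \ref{mainthm} is far from quasi-homogeneous. Here we show that, for weak adjacency, the equations can be put entirely into $T'$. In this section $k=\bC$.

\begin{theorem}\label{thmcstar}
Let $F_1,\dots,F_l\in\bZ[z_1,\dots,z_n]$ be given by a circuit. One can compute, in polynomial time, integers $a,b$ (in unary) and a type $T'$ such that the following are equivalent:
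\begin{itemize}
\item[i)] the $F_j$ have a common zero in $\bC^n$;
\item[ii)] some quasi-homogeneous germ of the type of $u^a+v^b$ deforms to $T'$;
\item[iii)] some germ of the type of $u^a+v^b$ deforms to $T'$.
\end{itemize}
\end{theorem}

If all entries of the matrix $\nu$ are equal to $h$, then $\bT(\nu)$ is the type of the germ $\prod_{i=1}^r(v^{h+1}-c_iu^h)$, with $c_i$ distinct and non-zero, whose sections are $c_ix^h$. This is the type of $u^{rh}+v^{r(h+1)}$. We therefore look for a pattern with constant sum, which restricts us to relations whose three divisors have the same degree.

\subsection{Relations of equal degrees}
Take the shifted circuit of the $F_j$, with one extra node $\xi_1+\xi_2$. To its inversion system, add the equations of lemma \ref{lemmahua} for the identities
$$(\xi_1+\xi_2)=(F_j+\xi_1)+\xi_2.$$
Let $\calQ$ be the enlarged set of unknowns. A solution of this system in which all nodes are non-zero gives a common zero of the $F_j$. Conversely, a common zero gives a non-degenerate solution with $z_P\neq0$ for all $P\neq o$. On the set $\calS=\calQ\sqcup\{\infty\}$ we consider the following relations.
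\begin{itemize}
\item[(S1)] $(A+B,\ 2M,\ C+\infty)$, for each equation (\ref{eqinversion}) of the system.
\item[(S2)] $(P,o,\infty)$, for each $P\in\calQ\setminus\{o\}$.
\end{itemize}

\begin{lemma}\label{lemmabalanced}
If a configuration of distinct points satisfies (S1) and (S2) with some initial values, then the $F_j$ have a common zero. Conversely, if they have a common zero, there is such a configuration for which the initial values are constant series.
\end{lemma}
\begin{proof}
Evaluating (S2) at $x_P$ and at $x_o$ shows that $|x_P-x_o|=|x_P-x_\infty|=|x_o-x_\infty|$. In the coordinate $w=(x-x_\infty)/(x_o-x_\infty)$, the points thus reduce to complex numbers with $w_\infty=0$, $w_o=1$, and $w_P\neq0,1$ for all other $P$. After division by $(x_o-x_\infty)^2$, a relation (S1) reduces to an identity
\begin{equation}\label{eqw}
\lambda_1(w-w_A)(w-w_B)-\lambda_2(w-w_M)^2=\lambda_3\,w(w-w_C),\qquad\lambda_i\in\bC^*.
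\end{equation}
Let $z$ be any fractional linear function of $w$ with a pole at $w=0$. Then $z-z_P$ is a non-zero multiple of $(w-w_P)/w$. Dividing by $w^2$ and comparing the coefficients of $z^2$, we see that the existence of an identity (\ref{eqw}) is equivalent to that of an identity
\begin{equation}\label{eqz}
(z-z_A)(z-z_B)-(z-z_M)^2=\lambda(z-z_C),\qquad\lambda\in\bC^*.
\end{equation}
Setting $z=z_C$ gives (\ref{eqinversion}). If we normalize $z$ by $z_o=0$ and $z_e=1$, we obtain a solution of the system with $z_P\neq0$ for $P\neq o$.

Conversely, a non-degenerate solution of (\ref{eqinversion}) satisfies (\ref{eqz}), because the left side is then a non-zero polynomial of degree at most one that vanishes at $z_C$. Given a common zero, take a solution as above and put $w=1/(z-c)$, with $c$ different from all $z_P$. Let $x_P=tw_P$ and $x_\infty=0$. By (\ref{eqw}), this configuration properly satisfies (S1) with constant $U,V,W$. The same holds for (S2), since $w_P$, $w_o$ and $0$ are distinct. Lemma \ref{lemmaopen} makes all the points distinct.
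\end{proof}

\subsection{A pattern with constant sum}
Number the relations (S1) and (S2) as $(\alpha_g,\beta_g,\gamma_g)$, $g=1,\dots,\ell$, and let $d_g\in\{1,2\}$ be the common degree of the three divisors. We use two indices $g1,g2$ of each level $g$, so that $r=2\ell$. Put $h_g=3g|\calS|+d_g$. This is a strictly increasing sequence. For $P\in\calS$, and for one additional point $*$, define
\begin{gather*}
\tilde\nu^P(0,g1)=3g+\alpha_g(P),\quad\tilde\nu^P(0,g2)=3g+\beta_g(P),\quad\tilde\nu^P(g1,g2)=3g+\gamma_g(P),\\
\tilde\nu^*(0,g1)=\tilde\nu^*(0,g2)=\tilde\nu^*(g1,g2)=h_\ell-h_g.
\end{gather*}
If $i$ and $j$ have different levels, then at each of these points the entries $(0,i)$ and $(0,j)$ are different. We define the entry $(i,j)$ to be the smaller of the two.

The sum over $\calS\cup\{*\}$ equals $h_\ell$ for the entries $(0,i)$ and $(g1,g2)$. For indices $i,j$ of levels $g<g'$, it equals $h_\ell-(h_{g'}-h_g)$. For each such pair we add $h_{g'}-h_g$ new points, at which the entry $(i,j)$ is $1$ and all other entries are $0$. Let $\calP$ be the resulting set of points, and obtain $\nu^P$ from $\tilde\nu^P$ by adding $2$ to every entry. Each $\nu^P$ is a contact matrix, and all entries of their sum equal $h=h_\ell+2|\calP|$. We take $a=rh$, $b=r(h+1)$ and $T'=\bT((\nu^P)_{P\in\calP})$. For a configuration, we write
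$$\Pi=\prod_{P\in\calP}(x-x_P),\qquad\Pi_g=(x-x_*)^{h_\ell-h_g}\prod_{P\in\calS}(x-x_P)^{3g}.$$

\subsection{Proof of Theorem \ref{thmcstar}}
Clearly ii) implies iii). Assume iii), and apply theorem \ref{thmpattern}. Since $\nu$ is constant, we can renumber the sections so that $\sigma_*$ is trivial. The series $p_i/\Pi^2$ has $h_\ell$ zeros, all in $\calS\cup\{*\}$. If $i$ has level $g$, exactly $h_g=3g|\calS|+d_g$ of them are in $\calS$. As $d_g<3$, the induction of \S\ref{proofrelations} shows that $\sigma_P$ preserves the levels for all $P\in\calS$.

Thus, after division by $\Pi^2\Pi_g$, the two sections of level $g$ take the form $U[\alpha']$ and $V[\beta']$. Here $\alpha'$ and $\beta'$ have degree $d_g$, and at each $P$ the pair $(\alpha'(P),\beta'(P))$ is a permutation of $(\alpha_g(P),\beta_g(P))$. The multiplicities involved are $(1,1,2)$ or $(1,1)$, and there is only one way to divide them into two parts with equal sums. Hence $\{\alpha',\beta'\}=\{\alpha_g,\beta_g\}$. The difference $U[\alpha']-V[\beta']$ is a lift of a series of order $d_g$, and it is divisible by $[\gamma_g]$. So it is a unit times $[\gamma_g]$. All the relations are therefore satisfied, and i) follows from lemma \ref{lemmabalanced}.

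Finally, assume i). Take the configuration of lemma \ref{lemmabalanced}, with units $U_g,V_g$, and a further point $x_*\in\fm$. Put
$$q_{g1}=b_g\Pi_gU_g[\alpha_g],\qquad q_{g2}=b_g\Pi_gV_g[\beta_g],\qquad b_g\in\bC^*.$$
These series reduce to monomials $c_ix^{h_\ell}$, and for general $b_g$ the $c_i$ are distinct. At the points of $\calS\cup\{*\}$, the $q_i$ and their differences vanish to the orders given by $\tilde\nu$. For $i,j$ of levels $g<g'$, the difference $q_i-q_j$ has $h_{g'}-h_g$ extra zeros. We must arrange that all these extra zeros are simple and distinct.

Let $\Theta=\prod_{P\in\calS\cup\{*\}}(x-x_P)^2$. Order the indices, and replace successively $q_i$ by $(1+\tau_i\Theta)q_i$ with $\tau_i\in\fm$. This changes neither the reductions nor, since $\gamma_g(P)\leq1$, any of the orders at $\calS\cup\{*\}$. For $j<i$ of a different level, the extra zeros of the new difference are the solutions of
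$$\omega_j(x)=\tau_i,\qquad\textrm{where }\omega_j=\frac{q_j-q_i}{\Theta q_i}.$$
The function $\omega_j$ has a pole at $x_*$, so it is not constant, and its derivative has only finitely many zeros in $\fm$. Hence, for all but finitely many $\tau_i$, these solutions are simple, and none of them is a zero of a difference $q_{j'}-q_{j''}$ with $j',j''<i$. This also implies that the solutions for different $j$ are different.

We use the extra zeros as the remaining points $x_P$. Then the series $p_i=\Pi^2q_i$ satisfy (\ref{eqpattern}) and reduce to $c_ix^h$. By theorem \ref{thmpattern}, the quasi-homogeneous germ $\prod_i(v^{h+1}-c_iu^h)$ deforms to $T'$. \qed

\section{Applications to the adjacency problem}\label{sectapplications}
We now draw the consequences for the problem discussed in the introduction. The first is that adjacencies express exact equations, and not only approximate ones.

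\begin{theorem}\label{thmequations}
Let $Z\subset\bA^n_\bZ$ be defined by polynomials given by a circuit. One can compute, in polynomial time, types $T$ and $T'$ such that over every algebraically closed field $k$
$$Z(k)\neq\emptyset\iff T\textrm{ is adjacent to }T'\iff T\textrm{ is weakly adjacent to }T'.$$
\end{theorem}

Applying this to $\Spec\bZ/N\bZ$ and $\Spec\bZ[1/N]$, we see that no criterion for adjacency can be independent of the characteristic.

\begin{corollary}
For every finite set $S$ of primes, there is a pair of types that is adjacent exactly when the characteristic of $k$ lies in $S$, and another that is adjacent exactly when it does not. \qed
\end{corollary}

If we take $\Phi'$ to be the identity in theorem \ref{mainthm}, the image of $\Phi$ is closed. We find that the dependence on moduli discovered by Pham can be arbitrary.

\begin{corollary}
For every closed subscheme $Y\subset\bA^d_\bZ$, there are types $T$ and $T'$, and a surjective analytic invariant $\kappa$ from the germs of type $T$ to $k^d$, such that $f$ deforms to $T'$ if and only if $\kappa(f)\in Y(k)$. \qed
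\end{corollary}

Following \cite{gss}, we call a system $\Phi$ of integer polynomials {\it approximately satisfiable} if $0\in\overline{\Phi(\bC^n)}$. Many degeneration problems have this form, for instance the computation of the border rank of a tensor. Deciding approximate satisfiability is NP-hard and lies in PSPACE (\cite[Thm. 2]{gss}).

\begin{theorem}\label{thmcomplexity}
Over $\bC$, the following problems are equivalent under polynomial-time many-one reductions:
\begin{itemize}
\item[i)] given two types $T$ and $T'$, decide whether $T$ is adjacent to $T'$;
\item[ii)] given two types $T$ and $T'$, decide whether $T$ is weakly adjacent to $T'$;
\item[iii)] given a circuit, decide whether its outputs are approximately satisfiable.
\end{itemize}
In particular, both versions of the adjacency problem are NP-hard and lie in PSPACE.
\end{theorem}

A hard problem could still have a topological answer, since the inclusion of Dynkin diagrams is itself difficult to test. Our last result rules out the classical candidates.

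\begin{theorem}\label{thmdynkin}
Weak adjacency is not transitive: there are types $T$, $T''$, $T'$ of multiplicity $150$ with $T\to T''$ and $T''\to T'$, such that no germ of type $T$ deforms to $T'$. Over $\bC$, they have the following properties:
\begin{itemize}
\item[i)] every Dynkin diagram of $T'$ is a full subdiagram of a Dynkin diagram of $T$, and so the Milnor lattice of $T'$ embeds primitively in that of $T$;
\item[ii)] every interval $(c,c+1]$ contains at least as many spectral numbers of $T$ as of $T'$.
\end{itemize}
\end{theorem}

\subsection{Proof of Theorem \ref{thmequations}}\label{proofequations}
We use the following weak form of Koll\'ar's effective Nullstellensatz \cite{kollar}, valid in every characteristic. {\it If polynomials $F_j\in k[z_1,\dots,z_n]$ of degree at most $D$, where $D\geq3$, have no common zero, then $1=\sum G_jF_j$ with $\deg G_j\leq D^{n+1}$.}

Let the $F_j$ define $Z$. If the circuit has size $L$, we can take $D=2^{L+2}$. Put $H=D^{n+1}$, and let $\Phi$ consist of all the polynomials $F_j$ and $z_i^HF_j$. By repeated squaring, $\Phi$ has a circuit of polynomial size. If $Z(k)\neq\emptyset$, then $0\in\Phi(k^n)$. If $Z(k)=\emptyset$, then a point $z\in K^n$ with $|\Phi(z)|<1$ would satisfy $|G_j(z)F_j(z)|<1$ for all $j$, which contradicts $\sum G_jF_j=1$. We conclude by (\ref{closure}) and the case $d=0$ of theorem \ref{mainthm}. \qed

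\subsection{Proof of Theorem \ref{thmcomplexity}}
Theorem \ref{mainthm} reduces iii) to both i) and ii). For the opposite direction, we first express deformations in terms of jets.

\subsubsection{The jets of a given type}\label{sectjets}
Let $N=1+\max(\mu(T),\mu(T'))$, and let $J$ be the space of $N$-jets of functions of $u,v$.

\begin{lemma}\label{lemmajets}
One can construct, in time polynomial in $N$, circuits for a polynomial map $\psi_T:\bA^b\to J$ and a non-zero polynomial $\theta_T$ with the following property. Over $\bC$ and over $K$, the image of $\{\theta_T\neq0\}$ under $\psi_T$ is the set of $N$-jets of germs of type $T$ that are not tangent to $u=0$.
\end{lemma}
\begin{proof}
Such a germ is a unit times the product of the norms of $v-y_i$, where $y_i$ is a Puiseux series in $u^{1/m_i}$ of order at least $1$, and $m_i$ is the multiplicity of the $i$-th branch. The type is equivalent to the characteristic exponents of the $y_i$ together with their exponents of contact (see \cite{wall}). Choose each $y_i$ in turn among its conjugates so as to have the highest possible order of coincidence with an earlier one. By the ultrametric inequality, every $y_i-y_j$ then has order equal to the exponent of contact.

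With this normalization, the type is expressed by two kinds of conditions on the coefficients. First, certain coefficients vanish, and $y_i$ and $y_j$ agree below their exponent of contact. We impose these conditions by omitting or repeating variables. Second, the characteristic coefficients and the constant term of the unit are non-zero, and the coefficients of $y_i$ and $y_j$ at the exponent of contact satisfy $c_i^q\neq c_j^q$. Here $q$ is the order of that exponent modulo the group generated by $1$ and the smaller characteristic exponents. We let $\theta_T$ be the product of the polynomials that are required not to vanish.

Terms with exponent greater than $N$ affect neither the type nor the jet, so the number of variables is polynomial in $N$. The norms are determinants of size $m_i\leq N$. Determinants \cite{berkowitz} and the ring operations on jets have circuits of polynomial size.
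\end{proof}

Let $\phi=\psi_{T'}:\bA^a\to J$, and let $X$ be the closure of its image. It contains the jets of all germs of type $T'$, because a general linear change of coordinates makes a germ transversal to $u=0$. We claim that {\it a germ $f$ deforms to $T'$ if and only if its jet $j^Nf$ lies in $X$.} Indeed, the jet of a lift of type $T'$ is a $K$-point of $X$, and it reduces to $j^Nf$. Conversely, if $j^Nf\in X$, then by (\ref{closure}) there is $z\in K^a$ with $|\phi(z)-j^Nf|<1$, and we may assume that $\theta_{T'}(z)\neq0$. Then $f+\phi(z)-j^Nf$ is a lift of $f$. It has type $T'$, since a germ is determined by its $(\mu+1)$-jet. The same argument, with a holomorphic arc in $X$, shows that our definition agrees with the analytic one.

Write $\psi=\psi_T$ and $\theta=\theta_T$. Let $D\geq3$ exceed the degrees of $\phi$, $\psi$ and $\theta$. The variety $X$ is irreducible of degree at most $D^a$, so it is the zero set of polynomials $E_j$ of degree at most $D^a$ (see \cite{heintz}). We do not need to compute them. Put $B=D^{a+1}+1$, so that $\deg(E_j\circ\psi)<B$. The exponents used below have polynomially many digits, and so the systems that we write have circuits of polynomial size.

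\subsubsection{Weak adjacency}
We have $T\to T'$ if and only if the equations $E_j(\psi(w))=0$ and $w_0\theta(w)=1$ have a complex solution $(w_0,w)$. Put $H=B^{b+2}+B$. Let $\Psi$ be the system obtained by multiplying $w_0\theta(w)-1$ and the components of $\phi(z)-\psi(w)$ by each of $1,w_0^H,\dots,w_b^H$. If $T\to T'$, then $\Psi$ is approximately satisfiable, with constant $w_0$ and $w$.

Conversely, suppose that $|\Psi|<1$ at a point with coordinates in $K$, and let $\omega=\max(1,|w_0|,|w|)$. Then $|\phi(z)-\psi(w)|$ and $|w_0\theta(w)-1|$ are less than $\omega^{-H}$. Since $E_j(\phi(z))=0$ and $|\psi(w)|\leq\omega^D$, we get $|E_j(\psi(w))|<\omega^{B-H}$. If $T$ were not weakly adjacent to $T'$, the effective Nullstellensatz would give an identity
$$1=G_0\cdot(w_0\theta-1)+\sum_jG_j\cdot(E_j\circ\psi),\qquad\deg G_j\leq B^{b+2}.$$
At our point every term on the right has absolute value less than $1$, a contradiction.

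\subsubsection{Adjacency}
The type $T$ is adjacent to $T'$ if and only if all $E_j\circ\psi$ vanish identically. Put $H=B^b$ and $w(s)=(s,s^B,\dots,s^{B^{b-1}})$. The substitution $w=w(s)$ turns a non-zero polynomial of degree less than $B$ into a non-zero polynomial in $s$ of degree less than $H$. Consider the system
$$s,\qquad ss'-1,\qquad s'^H\bigl(\phi(z)-\psi(w(s))\bigr).$$
Suppose that it has absolute value less than $1$ at a $K$-point. Then $0<|s|<1$ and $|\phi(z)-\psi(w(s))|<|s|^H$. Hence $|E_j(\psi(w(s)))|<|s|^H$. A non-zero complex polynomial of degree less than $H$ has absolute value greater than $|s|^H$ at $s$. Therefore $E_j\circ\psi=0$ for all $j$.

Conversely, if all $E_j\circ\psi$ vanish, then $\psi(w(t))$ is a $K$-point of $X$. The set $\phi(K^a)$ contains a non-empty Zariski open subset of $X(K)$, so it is dense in $X(K)$ for the absolute value. Taking $s=t$, $s'=1/t$ and a suitable $z$, we see that the system is approximately satisfiable. \qed

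\subsection{Proof of Theorem \ref{thmdynkin}}
Let $\calP=\{A,B,C,Q\}$, and consider the two relations
$$(A,\ B,\ 2C),\qquad(A,\ B,\ 2C+Q).$$
Let $(\nu^P)$ be the pattern of \S\ref{proofrelations} with $D=4$, and let $T$ and $T'$ be its types. The type $T$ has three branches of multiplicity $17$ and three of multiplicity $33$. Evaluating the two relations at $x_A$ gives
$$|x_A-x_B|=|x_A-x_C|^2,\qquad|x_A-x_B|=|x_A-x_C|^2\,|x_A-x_Q|.$$
This is impossible for distinct points of $\fm$. By theorem \ref{thmrelations}, no germ of type $T$ deforms to $T'$.

Let $T''=\bT(\nu^A+\nu^B+\nu^C,\ \nu^Q)$, a type with two tangent lines. The configuration $x_A=x_B=x_C=0$, $x_Q=t$ satisfies both relations, with $U_1=1+x$, $U_2=1+x(x-t)$ and $V_g=W_g=1$. Define series by (\ref{eqsections}), with $S_g=1$. They reduce to the sections of a germ of type $T$. Their contact matrices at $0$ and at $t$ are $\nu^A+\nu^B+\nu^C$ and $\nu^Q$. By lemma \ref{lemmalift}, $T\to T''$.

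The family $(\nu^A,\nu^B,\nu^C)$ is the pattern of \S\ref{proofrelations} for two copies of the relation $(A,B,2C)$ on the set $\{A,B,C\}$. This relation is satisfied by the distinct points $x_A=t$, $x_B=t+t^2$, $x_C=0$, since
$$(1+t+x)(x-t)-(x-t-t^2)=x^2.$$
Hence some germ of type $\bT(\nu^A+\nu^B+\nu^C)$ deforms to $\bT(\nu^A,\nu^B,\nu^C)$. Multiplying this deformation by a constant germ of type $\bT(\nu^Q)$ with tangent line $v=0$, we obtain $T''\to T'$.

Over $\bC$, the set of Dynkin diagrams and the spectrum of a plane curve singularity depend only on its type. In a deformation, a distinguished basis of vanishing cycles of the nearby singularity extends to one of the original singularity (see \cite{agv,ebeling}). Also, the number of spectral numbers in an interval $(c,c+1]$ does not increase \cite{steenbrink}. Applying these facts to the two deformations above gives i) and ii). \qed

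\end{document}
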